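\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumptions}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The size of the largest hole in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the ball $B(t)$ of first-passage percolation on $\Z^d$, with i.i.d.\ weights that have an exponential moment, and study its holes, i.e.\ the finite components of its complement. In the plane we show that almost surely, for all large $t$, every hole has diameter $O(\log t)$. For continuous weights, and more generally for useful weights, the largest hole has area of order $(\log t)^2$. No assumption is made on the limit shape. The best previous bounds on the area were $c\log t$ and $Ct\log t$.

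In every dimension, and for useful weights, we show that the largest hole has volume at least $c(\log t)^d$.

The lower bounds come from sparse networks of fast paths. The upper bound rests on a quantitative form of the statement that the limit shape is not a polygon.

MSC Primary: 60K35; Secondary: 82B43
\end{abstract}

\section{Introduction}

First-passage percolation is a basic model for the spread of an infection or a fluid through a random medium \cite{ADH}. The edges of $\Z^d$ receive i.i.d.\ non-negative weights, which are interpreted as crossing times, and $B(t)$ is the set of vertices that can be reached from the origin by time $t$. For exponential weights this is the bond version of the Eden growth model.

The shape theorem \cite{CD,Kesten} says that $B(t)/t$ converges to a deterministic convex body. On a finer scale the front is porous: it surrounds some groups of vertices before it reaches them. These groups are called \emph{holes}. In this paper we ask how large they can be.

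The boundary of $B(t)$ was studied by Damron, Hanson and Lam \cite{DHL}. Manin, Rold\'an and Schweinhart \cite{MRS} studied the topology of the Eden model and showed that arbitrarily large holes appear. Bounds on the volume $M(t)$ of the largest hole were obtained by Damron, Gold, Lam and Shen \cite{DGLS}. They prove that $M(t)\ge c\log t$ for all large $t$, in every dimension. For $d=2$ and weights with an exponential moment they prove $M(t)\le Ct\log t$. They improve this to $M(t)\le(\log t)^C$ under Newman's uniform curvature condition \cite{Newman}, which is unproved. They also ask whether the largest holes are longer in the radial than in the lateral direction.

We show that the correct order in the plane is $(\log t)^2$, and we raise the lower bound in dimension $d$ to $c(\log t)^d$. The holes in \cite{DGLS} are made by prescribing all weights in a region. We use the barrel-shaped geometry of that paper, and its idea of placing many traps just outside the ball, but we only prescribe the weights along a bounded number of paths. That networks of fast paths change the metric at a cost proportional to their length is the theme of the large deviation principle of Verges \cite{Verges}.

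For the upper bound we enclose a hole between two geodesics, as in \cite{DGLS}, and follow these geodesics through a sequence of scales, as in \cite{Newman}. The difficulty is to do so without curvature. A recent preprint of OpenAI \cite{OpenAI} shows that the planar limit shape is strictly convex for exponential weights and differentiable for gamma weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapt the differentiability proof to last-passage percolation with general weights. These statements are qualitative, whereas we have to add up errors over an unbounded number of scales. We therefore prove a different regularity property, with a rate and for general weights: two adjacent arcs of the limit shape that are almost flat have an almost flat union (Lemma \ref{lem:flat}). The plan of the proof, with parallel trials, a change of measure and a decomposition of a long path, is taken from the differentiability argument in \cite{OpenAI}. We do not use the results of \cite{OpenAI} or \cite{JRS}.

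\subsection{Outline of paper}

Section \ref{sec:def} contains the definitions and the main results. In Section \ref{sec:back} we collect known estimates for passage times, and in Section \ref{sec:heur} we explain the theorems informally. The lower bound is proved in Section \ref{sec:lower}. Section \ref{sec:flat} deals with the limit shape, and Section \ref{sec:upper} with the upper bound.

\section{Definitions, notation and main results}\label{sec:def}

\subsection{Basic notation}

Throughout $d\ge2$, and $e_1,\dots,e_d$ are the coordinate vectors. We write $|x|$ for the $\ell^1$ norm, in which all distances and diameters are measured, and $x^\perp=(x_2,\dots,x_d)$. Paths and connected sets refer to the nearest-neighbour graph. Paths need not be self-avoiding. The displacement of a path $P$, i.e.\ its last vertex minus its first, is denoted by $\vec P$.

The letters $c$ and $C$ denote positive constants, which may change from line to line. They may depend on $d$, on the weight distribution and on constants fixed earlier.

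\subsection{The model and assumptions on the weight distribution}

The edges of $\Z^d$ carry independent weights $\tau_e$, distributed as a non-negative random variable $\tau$. Let $r$ be the infimum of the support of $\tau$. Let $p_c$ and $\vec p_c$ be the critical probabilities of bond percolation and of oriented bond percolation on $\Z^d$.

\begin{assumption}
We use the following conditions.
\begin{itemize}
\item[(A1)] $\tau$ is not a.s.\ constant and $\PP(\tau=0)<p_c$.
\item[(A2)] $\EE[e^{\alpha\tau}]<\infty$ for some $\alpha>0$.
\item[(A3)] If $r>0$, then $\PP(\tau=r)<\vec p_c$.
\end{itemize}
\end{assumption}

Conditions (A1) and (A2) are in force in the whole paper. They are the hypotheses of the bound $Ct\log t$ in \cite{DGLS}. Distributions that satisfy (A1) and (A3) are called \emph{useful} \cite{BK93}. All continuous distributions are useful.

The weight $\tau(P)$ of a path is the sum of its edge weights, counted with multiplicity. The passage time $T(x,y)$ is the infimum of $\tau(P)$ over paths from $x$ to $y$, and a \emph{geodesic} is a self-avoiding path that attains it. Let
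$$B(t)=\{x\in\Z^d;\ T(0,x)\le t\}.$$
Almost surely geodesics exist and $B(t)$ is finite and connected \cite{Kesten}. A \emph{hole} is a finite connected component of $\Z^d\setminus B(t)$. We write $M(t)$ for the largest number of vertices of a hole and $D(t)$ for the largest diameter of a hole. Both are $0$ if there are no holes.

\subsection{The limit shape}

The time constant $\mu(x)=\lim_n \EE[T(0,nx)]/n$ extends to a norm on $\R^d$. It is invariant under the symmetries of the lattice and satisfies $\mu(x)\ge r|x|$. Its unit ball is the \emph{limit shape}. A linear functional $f$ \emph{supports} $\mu$ at $x\neq0$ if $f\le\mu$ and $f(x)=\mu(x)$.

For $d=2$ define $m(s)=\mu(e_1+se_2)$. This is a convex function of the \emph{slope} $s\in\R$, with Lipschitz constant at most $\mu(e_2)$. For a compact interval $I$, let $m_I$ be the affine function that agrees with $m$ at the endpoints of $I$, and put
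$$\Delta(I)=\max_{s\in I}\,\bigl(m_I(s)-m(s)\bigr).$$
Then $\Delta$ is increasing under inclusion, and $\Delta(I)=0$ if and only if $m$ is affine on $I$.

We call a slope $s$ \emph{regular} if no functional $f$ that supports $\mu$ at $(1,s)$ satisfies $f(z)=\mu(z)=r|z|$ for some $z\ne0$. Under (A3) every slope is regular, by \eqref{eq:useful} below.

\subsection{The main results}

Our first theorem concerns the plane.

\begin{theorem}\label{thm:plane}
Let $d=2$ and assume (A1) and (A2). There is a constant $C$ such that almost surely, for all large $t$,
$$D(t)\le C\log t\qquad\text{and}\qquad M(t)\le C(\log t)^2 .$$
If (A3) holds as well, then there is $c>0$ such that almost surely, for all large $t$,
$$D(t)\ge c\log t\qquad\text{and}\qquad M(t)\ge c(\log t)^2 .$$
\end{theorem}

The second half of this theorem is a special case of the following result.

\begin{theorem}\label{thm:lower}
Let $d\ge2$ and assume (A1)--(A3). There is $c>0$ such that almost surely, for all large $t$, some hole of $B(t)$ contains a lattice ball of radius $c\log t$. In particular, $\liminf_{t\to\infty}M(t)/(\log t)^d$ is a.s.\ bounded below by a positive constant.
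\end{theorem}

\begin{remark}
A planar set with at least $c(\log t)^2$ vertices and diameter at most $C\log t$ has width of order $\log t$ in every direction. So under (A1)--(A3) the radial and the lateral diameter of the largest planar hole are of the same order. This answers the question of \cite{DGLS} up to constant factors.
\end{remark}

\begin{remark}
We do not prove an upper bound for $d\ge3$, and we do not identify the constants. If (A3) fails, then our upper bound and the lower bound of \cite{DGLS} leave the order of $M(t)$ in the plane between $\log t$ and $(\log t)^2$.
\end{remark}

The upper bound is obtained from two lemmas. The first is about the limit shape.

\begin{lemma}\label{lem:flat}
Let $d=2$ and let $J$ be a compact interval of regular slopes. There is $\epsilon_0>0$ such that for all $\epsilon\in(0,\epsilon_0]$ and all intervals $I_-=[b_-,b]$ and $I_+=[b,b_+]$ in $J$,
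$$\max\bigl(\Delta(I_-),\Delta(I_+)\bigr)\le\epsilon\quad\Longrightarrow\quad\Delta(I_-\cup I_+)\le\epsilon^{1/300}.$$
\end{lemma}

The second says that a geodesic, seen from its endpoint, stays in a cone down to the logarithmic scale. It refers to events $G_n$ that are defined in Lemma \ref{lem:G} and a.s.\ hold for all large $n$.

\begin{lemma}\label{lem:cone}
Let $d=2$. There are angles $0<\alpha_1<\alpha_2<\alpha_3<\alpha_4<\pi/4$ and a constant $K_0$ such that the following holds on $G_n$, for all large $n$. Let $y$ be a vertex of a geodesic from $0$ to $z$ that is contained in $[-n,n]^2$, and let $|z-y|\ge K_0\log n$.
\begin{itemize}
\item[(i)] If $|\arg z|\le\alpha_3$, then $|\arg(z-y)|\le\alpha_4$.
\item[(ii)] If $\arg z\in[\alpha_2,\pi/2-\alpha_2]$, then $\arg(z-y)\in[\alpha_1,\pi/2-\alpha_1]$.
\end{itemize}
\end{lemma}

\section{First-passage percolation background}\label{sec:back}

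We use five results from the literature. Under (A1) and (A2), Talagrand's inequality \cite[Section 8.3]{Talagrand} (see also \cite[Chapter 3]{ADH}) gives
\begin{equation}\label{eq:tal}
\PP\bigl(|T(0,x)-\EE[T(0,x)]|\ge u\bigr)\le Ce^{-cu^2/|x|}\qquad\text{for }0\le u\le c|x|,
\end{equation}
and Alexander's theorem \cite{Alexander} gives
\begin{equation}\label{eq:alex}
\mu(x)\le\EE[T(0,x)]\le\mu(x)+C|x|^{1/2}\log|x|\qquad\text{for }|x|\ge2 .
\end{equation}
If (A3) holds too, then by \cite[Lemma 5.5]{BK93} there is $\beta>r$ such that
\begin{equation}\label{eq:useful}
\PP\bigl(T(0,x)\le\beta|x|\bigr)\le e^{-c|x|},\qquad\text{and hence}\qquad\mu(x)\ge\beta|x| .
\end{equation}
If $d=2$ and (A3) fails, then the limit shape is not a polygon \cite{AD}. Finally we need the BK inequality \cite{BK85,Kesten}: the probability that there are edge-disjoint paths from $x_i$ to $y_i$ of weight at most $t_i$, for $i=1,\dots,k$, is at most $\prod_i\PP(T(x_i,y_i)\le t_i)$.

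\begin{lemma}\label{lem:G}
There is a constant $C_0$ such that the event $G_n$ that
$$|T(x,y)-\mu(y-x)|\le C_0(\log n)^{1/3}\bigl(|y-x|+\log n\bigr)^{2/3}\quad\text{for all vertices }x,y\in[-n,n]^d$$
has probability at least $1-n^{-10}$ for all large $n$.
\end{lemma}

\begin{proof}
Take $K_1$ large, and then $K_2$ large. If $|y-x|\ge K_2\log n$, we use \eqref{eq:alex}, and \eqref{eq:tal} with $u=K_1(|y-x|\log n)^{1/2}$. Otherwise we bound $T(x,y)$ by the weight of a fixed path with $|y-x|$ edges, and use (A2) and Chernoff's bound to show that this weight is $O(\log n)$. For large $C_0$ the required inequality fails with probability $O(n^{-2d-11})$ in both cases. Now sum over $x$ and $y$.
\end{proof}

On $G_n$ we have in particular
\begin{equation}\label{eq:linear}
c|y-x|-C\log n\le T(x,y)\le C|y-x|+C\log n\qquad\text{for }x,y\in[-n,n]^d .
\end{equation}

We will twice use the following coupling. Let $a>r$ and let $U$ be a finite set of edges. To \emph{lower $U$ to $a$} means to replace every weight $\tau_e>a$ with $e\in U$ by an independent sample of $\tau$ conditioned on $\tau\le a$. No weight increases, and the new configuration has law $\PP(\,\cdot\mid\tau_e\le a\text{ for all }e\in U)$.

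\section{Heuristics}\label{sec:heur}

This section is informal and is not used in the proofs.

\subsection{The formation of a large hole}

The front offers polynomially many places for a rare event. So we should look for the largest hole that is formed with probability $t^{-c}$. Slowing down a region of diameter $\ell$ edge by edge has probability $e^{-C\ell^d}$, which only gives volume $\log t$. It is cheaper to speed up a bounded number of paths, which lead the infection around the region. The infection then spreads from these paths and closes the gaps between them before it reaches the centre. This has probability $e^{-C\ell}$. So $\ell$ can be of order $\log t$, and the volume of order $(\log t)^d$.

\subsection{The direction of a geodesic}

Where a planar hole closes, two geodesics arrive from very different directions. On the scale $t$, however, both come from the origin. Passage times at distance $R$ are given by $\mu$ up to an error of about $R^{2/3}$. Hence between the scales $R$ and $R^{4/5}$ the direction of a geodesic can only move along an almost flat arc of the limit shape. There are about $\log\log t$ such steps between the scales $t$ and $\log t$. On a polygon each step could cross a whole side, and the geodesic could turn around. Lemma \ref{lem:flat} shows that the union of all these arcs is still almost flat.

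\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

In this section (A3) holds and $\beta>r$ is as in \eqref{eq:useful}.

\subsection{Construction of a trap}

Let $A$ be a large integer. For an integer $\ell\geq1$ put $\ell_i=A^i\ell$. Let $\Lambda=\{x\in\Z^d;|x|\le\ell_3\}$ and $\partial\Lambda=\{x\in\Z^d;|x|=\ell_3\}$. We call $-\ell_3e_1$ the \emph{tip} and $\{x\in\Z^d;|x|\le\ell/2\}$ the \emph{core} of $\Lambda$.

Let $\Gamma\subset\R^2$ be the polygonal line with four sides through
$$(-\ell_3,0),\quad(-\ell_2,0),\quad(-\ell_2,\ell_1),\quad(\ell,\ell_1),\quad(\ell,0).$$
Its length is $\ell_*=\ell_3+2\ell_1+\ell$. Let $W=\{x\in\Z^d;(x_1,|x^\perp|)\in\Gamma\}$. For $x\in W$ let $\sigma(x)$ be the length of $\Gamma$ up to the point $(x_1,|x^\perp|)$, and put $\sigma=0$ on $\partial\Lambda$. The \emph{shell} $\{x\in W;x_1\ge-\ell_2\}$ meets every path from the core to infinity.

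We fix $A$ so large that for all $x,y\in W\cup\partial\Lambda$,
\begin{align}
|\sigma(x)-\sigma(y)|&\le|x-y|\qquad\text{if }|x-y|<\ell_2,\label{eq:s1}\\
r|\sigma(x)-\sigma(y)|&\le\beta|x-y|,\label{eq:s2}\\
r\sigma(x)+\beta|x|&\ge r\ell_*+\beta\ell.\label{eq:s3}
\end{align}
To see that this is possible, let first $x,y\in W$. If the part of $\Gamma$ between them is monotone in both coordinates, then $|\sigma(x)-\sigma(y)|\le|x-y|$. Otherwise it meets both vertical sides, so that $|x-y|\ge\ell_2$ and $|\sigma(x)-\sigma(y)|\le|x-y|+2\ell_1$. Next let $x\in W$ and $y\in\partial\Lambda$. If $x$ belongs to the first side, then $\sigma(x)=\ell_3-|x|\le|x-y|$. Otherwise $|x-y|\ge\ell_3-\ell_2-\ell_1$, which exceeds both $\ell_2$ and $r\ell_*/\beta$ for large $A$. This gives \eqref{eq:s1} and \eqref{eq:s2}.

For \eqref{eq:s3} consider $\ell_*-\sigma(x)-|x|$. It equals $-\ell$ on the fourth side, where $|x|\ge\ell$. It is at most $\ell$ on the third side, where $|x|\ge\ell_1$. It is at most $\ell+2\ell_1$ elsewhere, where $|x|\ge\ell_2$. In each case \eqref{eq:s3} follows from $\beta>r$ if $A$ is large.

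We say that $\Lambda$ is a \emph{trap} if
\begin{itemize}
\item[(T1)] every vertex of the shell is joined to the tip by a path in $\Lambda$ of weight at most $r\ell_*+\beta\ell/8$, and
\item[(T2)] every path in $\Lambda$ from $\partial\Lambda$ to the core has weight at least $r\ell_*+\beta\ell/2$.
\end{itemize}
This event depends only on the edges with both endpoints in $\Lambda$. We use the same terms for translates of $\Lambda$. By (A2) we can fix $C_1$ such that, for every $k$, a sum of at most $k$ independent weights exceeds $C_1k$ with probability at most $e^{-k}$.

\begin{lemma}\label{lem:trap}
For all large $\ell$, the set $\Lambda$ is a trap with probability at least $e^{-C\ell}$.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$, not depending on $\ell$, with $\eta\ell_*+dC_1\eta\ell\le\beta\ell/8$, and let $k=\lfloor\eta\ell\rfloor$. Every vertex $x$ of the shell is joined to the tip by a path in $W$ with $\sigma(x)\le\ell_*$ edges. This path follows the axis, increases $|x^\perp|$, moves in direction $e_1$ and then decreases $|x^\perp|$, as far as is needed. Choose a bounded number of vertices of the shell such that every vertex of the shell is within distance $k$ of one of them. Let $U$ be the set of edges of the corresponding paths. It has at most $C\ell$ elements.

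By \eqref{eq:useful} and the choice of $C_1$, the following two statements hold with probability tending to $1$ as $\ell\to\infty$. Firstly, $T(x,y)\ge\beta|x-y|$ for all $x,y\in\Lambda$ with $|x-y|\ge\ell/2$. Secondly, every axis-parallel segment in $\Lambda$ with at most $k$ edges has weight at most $C_1k$. Take such a configuration and lower $U$ to $r+\eta$. We show that the result is a trap. The lemma then follows, with the lower bound $\frac12\PP(\tau\le r+\eta)^{C\ell}$.

Every vertex of the shell can be reached along $U$ and then along at most $d$ segments. The weight of this path is at most $(r+\eta)\ell_*+dC_1k$, which proves (T1).

For (T2), cut the path at all its visits to $W\cup\partial\Lambda$, and consider a piece between consecutive visits $x$ and $y$. If $|x-y|<\ell_2$, its weight is at least $r|x-y|$. If $|x-y|\ge\ell_2$, it contains no edge of $U$, so its weight is at least $\beta|x-y|$. By \eqref{eq:s1} and \eqref{eq:s2} the weight is at least $r|\sigma(x)-\sigma(y)|$ in both cases. Thus the weight of the path up to its last visit $z$ is at least $r\sigma(z)$. The remaining piece contains no edge of $U$, and its endpoints are at distance at least $|z|-\ell/2\ge\ell/2$. The total weight is therefore at least $r\sigma(z)+\beta(|z|-\ell/2)$, and (T2) follows from \eqref{eq:s3}.
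\end{proof}

\subsection{Traps in front of the ball}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $n$ be a large integer. Take $\ell=\lfloor c_1\log n\rfloor$, with $c_1>0$ so small that the probability in Lemma \ref{lem:trap} is at least $n^{-1/10}$. Put $t_0=n-r\ell_*-\beta\ell/4$. Call a translate of $\Lambda$ \emph{available} if it is disjoint from $B(t_0)$ and its tip belongs to $B(t_0+\beta\ell/8)$.

If an available translate is a trap, then its shell is contained in $B(n)$ by (T1), and its core is disjoint from $B(n+\beta\ell/4)$ by (T2). So its core lies in a hole of $B(t)$ for every $t\in[n,n+1]$. By the Borel--Cantelli lemma it suffices to show that there is an available trap with probability $1-O(n^{-2})$. We do this in three steps.
\begin{enumerate}
\item Find many vertices of $B(t_0)$ with an empty cone in front of them.
\item Place an available translate in each of these cones.
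\item Show that one of these translates is a trap.
\end{enumerate}

\noindent\textbf{Step 1:}
For $1\le i\le n^{1/5}$ let $p_i$ be the positive multiple of $e_1+in^{-1/4}e_2$ with $\mu(p_i)=t_0$. These points are at distance at least $cn^{3/4}$ from each other. Let $f_i$ support $\mu$ at $p_i$. Then
\begin{equation}\label{eq:fi}
f_i(e_1)\ge(1-2n^{-1/20})\mu(e_1)\qquad\text{and}\qquad|f_i(e_j)|\le\mu(e_1)\quad\text{for all }j .
\end{equation}
Let $z_i$ maximize $f_i(z)-(\log n)^{-2}|z-p_i|$ over $z\in B(t_0)$, with ties broken by a fixed rule.

On $G_{n^2}$ we have $f_i\le t_0+n^{0.68}$ on $B(t_0)$, and $B(t_0)$ has a vertex within distance $Cn^{0.68}$ of $p_i$. So on this event
\begin{equation}\label{eq:zi}
|z_i-p_i|\le n^{0.7}\qquad\text{for all }i.
\end{equation}
By maximality, $z_i+v\in B(t_0)$ implies $f_i(v)\le(\log n)^{-2}|v|$. Comparing this with \eqref{eq:fi} shows that for large $n$,
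\begin{equation}\label{eq:empty}
z_i+v\notin B(t_0)\qquad\text{if }v\in\Z^d,\ |v|\le3\ell_3\text{ and }v_1>|v^\perp| .
\end{equation}

\noindent\textbf{Step 2:}
Let $k=\lceil\ell^{3/4}\rceil$ and $k'=\lceil\ell^{1/3}\rceil$, and put $Q_z=z+[-k,dk]\times[-k,k]^{d-1}$. A \emph{line} of $Q_z$ is a maximal lattice segment in $Q_z$ in direction $e_1$ or $e_2$. It is \emph{slow} if its weight exceeds $C_1(d+1)k$. Call $Q_z$ \emph{good} if it has fewer than $k'$ slow lines in each of the two directions. Parallel lines have independent weights, so $Q_z$ fails to be good with probability at most $2(Ck^{d-1}e^{-k})^{k'}$. This decays faster than any power of $n$. By a union bound over $z\in[-n^2,n^2]^d$, the event $H$ that \eqref{eq:zi} holds and all $Q_{z_i}$ are good has probability $1-O(n^{-2})$.

Assume that $H$ occurs. The connected set $B(t_0)$ has at least $k>(k')^2$ vertices in $Q_{z_i}$. A vertex is determined by the two lines through it, so one of these vertices lies on a line that is not slow. If this line has direction $e_2$, it meets $2k+1>k'$ lines in direction $e_1$, one of which is not slow. In either case we reach a vertex $y_i\in Q_{z_i}$ with $(y_i-z_i)_1=dk$ and
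$$T(0,y_i)\le t_0+2C_1(d+1)k\le t_0+\beta\ell/8 .$$
We choose $y_i$ as a function of $B(t_0)$ and of the weights in $Q_{z_i}$.

Let $\Lambda_i$ be the translate of $\Lambda$ with tip $y_i$. Every $x\in\Lambda_i$ satisfies $(x-y_i)_1\ge|(x-y_i)^\perp|$, so $v=x-z_i$ satisfies $v_1-|v^\perp|\ge k$. By \eqref{eq:empty}, $\Lambda_i$ is available.

\medskip\noindent\textbf{Step 3:}
For a finite set $V$, the event $\{B(t_0)=V\}$ depends only on the edges with an endpoint in $V$. Condition on $B(t_0)$, on the weights of the edges that touch it, and on the weights of the edges inside the boxes $Q_{z_i}$. This determines $H$ and the $\Lambda_i$, and the other weights remain i.i.d.\ with their original law. On $H$ the sets $\Lambda_i$ are disjoint, and they contain none of the edges on which we conditioned. So the conditional probability that none of them is a trap is at most $(1-n^{-1/10})^{\lfloor n^{1/5}\rfloor}=O(n^{-2})$.
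\end{proof}

\section{Proof of Lemma \ref{lem:flat}}\label{sec:flat}

From now on $d=2$. Suppose that the lemma is false. Then there is a sequence $\epsilon\to0$, with intervals $I_\pm$ depending on $\epsilon$, such that $\Delta(I_\pm)\le\epsilon$ and $\Delta(I_-\cup I_+)>\epsilon^{1/300}$. Put
$$w=\lfloor\epsilon^{-1/12}\rfloor,\qquad\delta=w^{-1/20},\qquad\nu=\lceil(\log w)^2\rceil .$$
All statements below are for large $w$, and constants do not depend on $w$.

Let $a_-\le a_+$ be the slopes of $m_{I_-}$ and $m_{I_+}$, and let $\lambda$ be the smaller of the lengths of $I_-$ and $I_+$. Comparing the long chord with the two short ones gives $\Delta(I_-\cup I_+)\le\epsilon+(a_+-a_-)\lambda$. So $(a_+-a_-)\lambda\ge cw^{-1/25}$. Both factors are bounded, and hence $a_+-a_-\ge2\delta$ and $\lambda\ge\delta$.

Define the linear functionals
$$h(z)=z_2-bz_1,\qquad f_\pm(z)=m(b)z_1+a_\pm h(z),\qquad f=(f_++f_-)/2 .$$
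They satisfy
\begin{align}
f_\pm(z)&\le\mu(z)+\epsilon|z|&&\text{for all }z,\label{eq:f1}\\
f_\pm(z)&\ge\mu(z)&&\text{if }z_1>0\text{ and }0\le\pm h(z)\le\delta z_1,\label{eq:f2}\\
\max(f_+(z),f_-(z))&\ge f(z)+\delta|h(z)|&&\text{for all }z.\label{eq:f3}
\end{align}
Indeed, $f_\pm(1,s)=m_{I_\pm}(s)$. This lies between $m(s)$ and $m(s)+\epsilon$ on $I_\pm$, and is at most $m(s)$ elsewhere. That gives \eqref{eq:f2}, and \eqref{eq:f1} for $z_1>0$. For $z_1\le0$ the triangle inequality gives $\mu(z)\ge\mu(e_2)|h(z)|-m(b)|z_1|\ge f_\pm(z)$. Inequality \eqref{eq:f3} follows from $a_+-a_-\ge2\delta$.

After passing to a subsequence, $b$ converges to some $b_*\in J$, and $f$ converges to a functional $f_*$ that supports $\mu$ at $(1,b_*)$. Since $b_*$ is regular, the non-negative functions $\mu(z)-f_*(z)$ and $\mu(z)-r|z|$ have no common zero other than $0$. So there is a constant $\kappa>0$ with
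\begin{equation}\label{eq:kappa}
2\mu(z)-f(z)-r|z|\ge\kappa|z|\qquad\text{for all }z .
\end{equation}

The \emph{gains} of a path are $g_\pm(P)=f_\pm(\vec P)-\tau(P)$. They are additive under concatenation. Write $G=G_{w^{13}}$ and $Q=[-w^{13},w^{13}]^2$. On $G$, for all $x,y\in Q$ with $|y-x|\le w^{1.11}$ and all paths $P$ from $x$ to $y$,
\begin{equation}\label{eq:short}
|T(x,y)-\mu(y-x)|\le w^{3/4}\qquad\text{and}\qquad g_\pm(P)\le2w^{3/4}.
\end{equation}
The rest of the proof has four steps.
\begin{enumerate}
\item Show that a gain of $w^{4/5}$ in a strip of width $4w$ has probability at most $1/2$.
\item Deduce that a gain of $w^{9/10}$ in such a strip is very unlikely.
\item Show that a path which stays in the strip over a distance $w^4$ is slow.
\item Show that a long geodesic is then slower than $G$ allows.
\end{enumerate}

\noindent\textbf{Step 1:}
\emph{Column $i$} is the set $\{z\in\Z^2;z_1=i\}$. For $x\in\Z^2$, an \emph{$x$-crossing} is a path from column $x_1$ to a column $j\in(x_1,x_1+w^4]$, whose other vertices lie strictly between these columns, and all of whose vertices $z$ satisfy $|h(z-x)|\le2w$. It need not start at $x$. Let $A^\pm_x$ be the event that some $x$-crossing has $g_\pm\ge w^{4/5}$. Its probability does not depend on $x$. We claim that
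\begin{equation}\label{eq:half}
\PP(A_x^\pm)\le1/2 .
\end{equation}

Suppose that $\PP(A_x^+)>1/2$. For $z\in\Z^2$ choose $x^1,\dots,x^\nu$ in column $z_1+\lceil w^{1.1}\rceil$ with $|h(x^k-z)-5kw|\le1$. The events $A^+_{x^k}$ concern disjoint strips, so they all fail with probability at most $2^{-\nu}$. By a union bound there is a configuration in $G$ in which, for every $z\in Q$, one of these events occurs. We fix this configuration.

Let $|z|\le w^{13}/2$, and let $y$ and $z'$ be the first and the last vertex of a successful crossing for $z$. Then $|z'-z|\le Cw^4$ and
$$0\le h(y-z)\le(5\nu+3)w\le\delta(y-z)_1 .$$
By \eqref{eq:f2} and \eqref{eq:short}, $T(z,y)\le f_+(y-z)+w^{3/4}$. Hence $f_+(z'-z)-T(z,z')\ge w^{4/5}/2$. We start at the origin and repeat this move $w^8$ times. We arrive at a vertex $z$ with
$$|z|\le Cw^{12}\qquad\text{and}\qquad f_+(z)-T(0,z)\ge w^{8.8}/2 .$$
But $G$ and \eqref{eq:f1} give $f_+(z)-T(0,z)\le Cw^8\log w$, a contradiction. For $A_x^-$ we replace $5kw$ by $-5kw$. This proves \eqref{eq:half}.

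\medskip\noindent\textbf{Step 2:}
Let $E_x$ be the event that there is a path $P$ from $x$, all of whose vertices $z$ satisfy $|h(z-x)|\le3w/2$, with $|(\vec P)_1|\le w^4$ and $\max(g_+(P),g_-(P))>w^{9/10}$. We claim that
\begin{equation}\label{eq:E}
\PP(E_x)\le2w^{-130}.
\end{equation}

We may take $x=0$, and we first consider $g_+$. For every integer $i$ choose $u^i$ in column $i$ with $|h(u^i)|\le1$. Let $i_0=0$. Let $i_{k+1}$ be the first column reached by a $u^{i_k}$-crossing with $g_+\ge w^{4/5}$, and put $i_{k+1}=\infty$ if there is none or if $i_k=\infty$. The event $\{i_k=i\}$ depends only on edges with an endpoint to the left of column $i$. It is therefore independent of $A^+_{u^i}$. By \eqref{eq:half}, $\PP(i_\nu<\infty)\le2^{-\nu}$.

Assume that $i_\nu=\infty$ and that $G$ occurs. Let $P$ be a path from $0$ in the strip $\{|h|\le3w/2\}$ that ends in column $j$, where $|j|\le w^4$. If $j\le0$, then either $|\vec P|\le w^{1.11}$ or $f_+(\vec P)<0$, so $g_+(P)\le2w^{3/4}$.

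Let $j>0$. For each $k$ with $i_k\le j$ put $j_k=\min(i_{k+1}-1,j)$. Let $P_k$ be the part of $P$ that ends at the first visit to column $j_k$ and starts at the last visit to column $i_k$ up to that time. It is either a single vertex or a $u^{i_k}$-crossing that ends before column $i_{k+1}$. So $g_+(P_k)<w^{4/5}$. There are at most $\nu$ such parts, and they occur in order along $P$. The rest of $P$ consists of at most $\nu+1$ pieces. Each joins two vertices of the strip in equal or adjacent columns, so \eqref{eq:short} applies to it. Hence
$$g_+(P)\le\nu w^{4/5}+2(\nu+1)w^{3/4}\le w^{9/10}.$$
The same argument applies to $g_-$. So $\PP(E_0)\le2^{1-\nu}+\PP(G^c)$, which gives \eqref{eq:E}.

\medskip\noindent\textbf{Step 3:}
Let $R=\{z\in\Z^2;|z_1|\le w^4,\ |h(z)|\le5w/4\}$. Let $E'_x$ be the event that there is a self-avoiding path $P$ in $x+R$, from $x$ to column $x_1+w^4$, with $\tau(P)\le f(\vec P)+w$. We claim that
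\begin{equation}\label{eq:Eprime}
\PP(E'_x)\le Cw^{-65}.
\end{equation}
We take $x=0$ and show that a small perturbation of the weights turns $E'_0$ into $E_0$. This is in the spirit of the fluctuation bounds of Newman and Piza \cite{NP}.

Fix a small $\eta>0$ and then a large integer $K$. Cut a self-avoiding path from $0$ into \emph{links}, each of which ends when it first reaches distance $K$ from its first vertex, and a remainder with displacement less than $K$. A link with displacement $z$ is \emph{fast} if its weight is at most $\mu(z)-\eta K$. By \eqref{eq:tal}, \eqref{eq:alex} and the BK inequality, the probability that some such path has $k$ links, of which at least $\eta k$ are fast, is at most
$$(4K)^k\,2^k\,\bigl(Ce^{-c\eta^2K}\bigr)^{\eta k}\le2^{-k}.$$
Let $F$ be the event that this happens for no $k\ge w^4/K-1$. Then $\PP(F^c)\le Ce^{-cw^4}$.

On $E'_0\cap F$, take a path $P$ as in the definition of $E'_0$. Let $z^1,\dots,z^k$ be the displacements of its links, so that $k\ge w^4/K-1$. Let $t_j\in[rK,CK]$ be the minimum of $\mu(z^j)$ and the weight of link $j$. The quantity $2t_j-f(z^j)-rK$ is always at least $-CK$. By \eqref{eq:kappa} it is at least $(\kappa-2\eta)K$ if link $j$ is not fast. Here $C$ does not depend on $\eta$ or $K$, so for small $\eta$
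$$\sum_{j=1}^k\bigl(2t_j-f(z^j)-rK\bigr)\ge\kappa kK/2 .$$
On the other hand $\sum_j(t_j-f(z^j))\le w+CK$. Therefore $\sum_j(t_j-rK)\ge\kappa kK/4$. It follows that at least $cw^4$ links of $P$ have weight at least $(r+\kappa/8)K$. We call these links \emph{heavy}.

For every pair $(y,y')$ with $y\in R$ and $|y'-y|=K$, fix a path from $y$ to $y'$ with $K$ edges, called a \emph{shortcut}. There are at most $Cw^5$ shortcuts. Select each with probability $q=w^{-5/2}$, independently of each other and of the weights. Let $U$ be the set of edges of the selected shortcuts, and lower $U$ to $a=r+\kappa/16$. Let $\tilde\PP$ be the law of the resulting weights.

Given a configuration in $E'_0\cap F$, with probability at least $1/2$ the shortcuts of at least $cw^{3/2}$ heavy links are selected. Replace these links by their shortcuts. The new path stays in $\{|h|\le3w/2\}$, and its new weight is at most $f(\vec P)+w-cw^{3/2}$. By \eqref{eq:f3} the new configuration belongs to $E_0$. So
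\begin{equation}\label{eq:tilt}
\PP(E'_0\cap F)\le2\,\tilde\PP(E_0).
\end{equation}

Let $\rho=\PP(\tau\le a)>0$. The density $Z$ of $\tilde\PP$ with respect to $\PP$ is the average over $U$ of $\rho^{-\#U}\mathbf 1(\tau_e\le a\text{ for all }e\in U)$. Hence $\EE[Z^2]=\EE[\rho^{-\#(U\cap U')}]$, where $U'$ is an independent copy of $U$. Let $Y$ be the number of shortcuts selected for $U'$. At most $CY$ shortcuts have an edge in $U'$, and each contributes at most $K$ edges to $U\cap U'$ if it is selected for $U$. So
$$\EE[Z^2]\le\EE\bigl[(1+q\rho^{-K})^{CY}\bigr]\le\EE[e^{CqY}]\le\exp(Cq^2w^5)\le C .$$
By the Cauchy--Schwarz inequality, $\tilde\PP(E_0)\le C\,\PP(E_0)^{1/2}$. Together with \eqref{eq:E} and \eqref{eq:tilt} this proves \eqref{eq:Eprime}.

\medskip\noindent\textbf{Step 4:}
The box $Q$ has $O(w^{26})$ vertices. So with probability tending to $1$, the event $G$ occurs and none of the events $E_x$ and $E'_x$ with $x\in Q$ occurs. Take such a configuration and a geodesic from $0$ to $z=(w^{12},\lfloor bw^{12}\rfloor)$. By \eqref{eq:linear} it stays in $Q$. Cut it into pieces, each of which ends as soon as the first coordinate has changed by $w^4$ or $h$ has changed by at least $w$, and a remainder. There are at least $w^8-1$ pieces, and a piece that starts at $x$ lies in $x+R$. For a piece $P$ there are three possibilities.
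\begin{itemize}
\item If $|h(\vec P)|\ge w$, then $\tau(P)\ge f(\vec P)+\delta w-w^{9/10}$, by \eqref{eq:f3} and because $E_x$ fails.
\item If $(\vec P)_1=w^4$, then $\tau(P)>f(\vec P)+w$, because $E'_x$ fails.
\item If $(\vec P)_1=-w^4$, then $\tau(P)\ge0\ge f(\vec P)+w$.
\end{itemize}
In all cases $\tau(P)-f(\vec P)\ge w^{0.95}/2$. For the remainder this difference is at least $-w^{9/10}$. Since $f(z)=\mu(z)+O(1)$, we obtain $T(0,z)-\mu(z)\ge cw^{8.95}$. But on $G$ this difference is at most $Cw^8\log w$. This contradiction proves Lemma \ref{lem:flat}. \qed

\section{The upper bound in the plane}\label{sec:upper}

\subsection{Arcs that a geodesic cannot cross}

A \emph{barrier} is a compact interval of regular slopes on which $m$ is not affine.

\begin{lemma}\label{lem:exist}
There are two disjoint barriers in $(0,1)$.
\end{lemma}

\begin{proof}
We first note that the limit shape is not a polygon. If (A3) fails, this is the result of \cite{AD}. If (A3) holds, all slopes are regular. A vertex of a polygon would then give adjacent intervals with $\Delta(I_\pm)=0$ and $\Delta(I_-\cup I_+)>0$, contrary to Lemma \ref{lem:flat}.

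Call a slope \emph{extreme} if $m$ is not affine on any neighbourhood of it. By symmetry there are infinitely many extreme slopes in $(0,1)$. The zero set of the non-negative convex function $m(s)-r(1+s)$ on $[0,1]$ is empty or an interval, and contains at most two extreme slopes. So there are extreme slopes $0<s_1<\dots<s_8<1$ such that $m(s)>r(1+s)$ on $[s_1,s_8]$.

Let $f$ support $\mu$ at $(1,s)$, where $s\in[s_2,s_7]$. The convex cone $\{f=\mu\}$ contains $(1,s)$, and its interior contains neither $(1,s_1)$ nor $(1,s_8)$. So it lies in the cone spanned by these two vectors, and $s$ is regular. Hence $[s_2,s_4]$ and $[s_5,s_7]$ are barriers.
\end{proof}

The proof of the next lemma uses the chain argument of Frink \cite{Frink}. Define $p>0$ by $300^{2p}=2$, and let $\psi(\epsilon)=(\log(1/\epsilon))^{-p}$ for $\epsilon\in(0,1)$.

\begin{lemma}\label{lem:cover}
For every barrier $J$ there is $c_J>0$ with the following property. If $J$ is a finite union of compact intervals $I_j$ with $\Delta(I_j)\le\epsilon_j\in(0,1)$, then $\sum_j\psi(\epsilon_j)\ge c_J$.
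\end{lemma}

\begin{proof}
Say that $I$ has \emph{size at most} $u>0$ if $\Delta(I)\le\psi^{-1}(u)$. Note that $\psi(\epsilon^{1/300^2})=2\psi(\epsilon)$. So, by two applications of Lemma \ref{lem:flat}, there is $u_0>0$ such that the union of at most three consecutive intervals in $J$, each of size at most $u\le u_0$, has size at most $2u$.

Now consider any finite number of consecutive intervals, of sizes at most $u_j$, with $u=\sum_ju_j\le u_0$. We show by induction on their number that their union has size at most $2u$. Choose one of them such that the $u_j$ to its left add up to at most $u/2$, and so do those to its right. By the induction hypothesis the left part and the right part have size at most $u$. The chosen interval has size at most $u$ as well, and the claim follows.

Since $\Delta$ is increasing, we may discard and shrink some of the $I_j$ so that they become consecutive. Thus $u=\sum_j\psi(\epsilon_j)$ satisfies $u>u_0$ or $\Delta(J)\le\psi^{-1}(2u)$. As $\Delta(J)>0$, the lemma follows.
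\end{proof}

\subsection{Proof of Lemma \ref{lem:cone}}

Let $[\alpha_1,\alpha_2]$ and $[\alpha_3,\alpha_4]$ be the arcs of directions that correspond to the barriers of Lemma \ref{lem:exist}. We call these arcs, and their images under the symmetries of the lattice, \emph{barrier arcs}.

Let $L=\log n$. For a large constant $\lambda$ and $j\ge0$, put
$$\lambda_j=\lambda(5/4)^j\qquad\text{and}\qquad R_j=Le^{\lambda_j}.$$
In the next two paragraphs $c$ and $C$ do not depend on $\lambda$. Assume that $G_n$ occurs. Let $V_j$ be the set of vertices $x$ of the geodesic with $R_j\le T(x,z)\le2R_{j+1}$. By \eqref{eq:linear} every edge of the geodesic has weight at most $CL\le R_0$. So if $V_{j+1}$ is non-empty, then it meets $V_j$.

Suppose that $V_j$ is non-empty. Let $x^j$ be its first vertex, counted from the origin, and let $f_j$ support $\mu$ at $z-x^j$. For $x\in V_j$ we have $T(x^j,x)+T(x,z)=T(x^j,z)\le2R_{j+1}$. By \eqref{eq:linear} the three distances involved are at most $CR_{j+1}$, while $\mu(z-x)\ge cR_j$. So the definition of $G_n$ gives
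\begin{align*}
\mu(z-x)-f_j(z-x)&\le\mu(z-x)+\mu(x-x^j)-\mu(z-x^j)\\
&\le CL^{1/3}R_{j+1}^{2/3}=Ce^{-\lambda_j/6}R_j .
\end{align*}
For large $\lambda$ it follows that $z-V_j$ is contained in the closed convex cone
$$\mathcal K_j=\bigl\{v\in\R^2;\ f_j(v)\ge(1-e^{-\lambda_j/7})\mu(v)\bigr\}.$$

Let $\Theta$ be the set of directions of the non-zero vectors in these finitely many cones. Consecutive cones share a non-zero vector, so $\Theta$ is connected. We claim that $\Theta$ contains no barrier arc if $\lambda$ is large. By symmetry it is enough to consider the arc of one of the two barriers $J$. On the interval $I_j=\{s\in J;(1,s)\in\mathcal K_j\}$ we have $0\le m(s)-f_j(1,s)\le Ce^{-\lambda_j/7}$. So $\Delta(I_j)\le e^{-\lambda_j/8}$ whenever $I_j$ is non-empty. Moreover,
$$\sum_{j\ge0}\psi\bigl(e^{-\lambda_j/8}\bigr)=(8/\lambda)^p\sum_{j\ge0}(4/5)^{jp}<c_J$$
for large $\lambda$. By Lemma \ref{lem:cover} the intervals $I_j$ do not cover $J$, which proves the claim.

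Fix such a $\lambda$. By \eqref{eq:linear} we can choose $K_0$ such that $|z-y|\ge K_0L$ implies $T(y,z)\ge R_0$. Then both $y$ and $0$ belong to $\bigcup_jV_j$, so $\Theta$ contains the directions of $z-y$ and of $z$. If (i) failed, the connected set $\Theta$ would contain $[\alpha_3,\alpha_4]$ or $[-\alpha_4,-\alpha_3]$. If (ii) failed, it would contain $[\alpha_1,\alpha_2]$ or $[\pi/2-\alpha_2,\pi/2-\alpha_1]$. All four are barrier arcs. \qed

\subsection{Proof of Theorem \ref{thm:plane}}

The lower bounds follow from Theorem \ref{thm:lower}. Since $M(t)\le(D(t)+1)^2$, it remains to bound $D(t)$.

Let $n=\lceil t\rceil^2$ and $L=\log n$. By the Borel--Cantelli lemma, almost surely $G_n$ occurs for all large $t$. By \eqref{eq:linear} and the connectedness of $B(t)$ we then have
\begin{equation}\label{eq:balls}
\{x\in\Z^2;|x|\le ct\}\subset B(t)\subset\{x\in\Z^2;|x|\le Ct\}.
\end{equation}
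Let $S$ be a hole of $B(t)$. We proceed in two steps.
\begin{enumerate}
\item Show that, up to an error $O(L)$, the hole lies in a cone behind a vertex $z\in B(t)$ adjacent to $S$.
\item Show that a vertex of $S$ far from $z$ would be reached before $z$.
\end{enumerate}

\noindent\textbf{Step 1:}
The outer boundary of $S$ is a circuit of dual edges around $S$. Each of them crosses an edge from $S$ to $B(t)$. Listing the endpoints in $B(t)$ in order, we get vertices $z^0,z^1,\dots,z^k=z^0$, each adjacent to $S$, such that consecutive ones lie on a common face of the lattice. The closed polygon through them has non-zero winding number around the vertices of $S$.

Choose geodesics $\gamma_i$ from $0$ to $z^i$, with $\gamma_k=\gamma_0$. They lie in $B(t)$. Consider the loops that follow $\gamma_i$, then the segment from $z^i$ to $z^{i+1}$, and then $\gamma_{i+1}$ backwards. They meet neither the vertices of $S$ nor the edges between these vertices, so each has a constant winding number on $S$. These winding numbers add up to that of the polygon. Hence one of them is non-zero, and for this $i$ the hole $S$ lies in the convex hull of $\gamma_i\cup\gamma_{i+1}$. Write $z=z^i$ and $\gamma=\gamma_i$.

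By \eqref{eq:balls}, $|z|\ge ct-1$, while $|z^{i+1}-z|\le2$. The ranges of $\arg z$ in the two cases of Lemma \ref{lem:cone} overlap. So, after applying a symmetry of the lattice, $z$ and $z^{i+1}$ fall under the same case when $t$ is large. Let $\mathcal C$ be the closed convex cone in the conclusion of that case. Both geodesics lie within distance $K_0L+2$ of the convex set $z-\mathcal C$. The same is then true of $S$.

\medskip\noindent\textbf{Step 2:}
We use coordinates with respect to the basis $e_1+e_2$, $e_1-e_2$ in case (i), and with respect to $e_1$, $e_2$ in case (ii). The norm $\mu$ is invariant under a change of sign of either coordinate. It is therefore non-decreasing in the absolute value of each. Since $0<\alpha_1<\alpha_4<\pi/4$, there is a constant $c_2\in(0,1)$ such that both coordinates of every $v\in\mathcal C$ lie in $[c_2|v|,|v|]$.

Let $v,v'\in\mathcal C$ with $0<|v|\le c_2|v'|$. Then each coordinate of $v'-v$ lies between $0$ and $1-c_2|v|/|v'|$ times the same coordinate of $v'$. Hence
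\begin{equation}\label{eq:acute}
\mu(v'-v)\le\Bigl(1-c_2\frac{|v|}{|v'|}\Bigr)\mu(v')\le\mu(v')-c|v| .
\end{equation}

Let $R=\lceil KL\rceil$, where $K$ is a large constant. The constants $c$ and $C$ below do not depend on $K$. Suppose that $S$ has diameter larger than $2R$. As $S$ is connected and adjacent to $z$, it contains a vertex $x$ with $|z-x|=R$. By Step 1 there is $v\in\mathcal C$ with $|z-x-v|\le K_0L+2$, and for large $K$ we have $R/2\le|v|\le2R$.

For large $t$ the geodesic $\gamma$ has a vertex $y$ with $|z-y|=\lceil2R/c_2\rceil$. By Lemma \ref{lem:cone}, $v'=z-y$ belongs to $\mathcal C$. Using $G_n$ and then \eqref{eq:acute}, we obtain
\begin{align*}
T(0,x)&\le T(0,z)-T(y,z)+T(y,x)\\
&\le t-\mu(v')+\mu(v'-v)+CL+CL^{1/3}R^{2/3}\\
&\le t-\bigl(cK-C-CK^{2/3}\bigr)L .
\end{align*}
For large $K$ this is less than $t$, which contradicts $x\in S$. So every hole has diameter at most $2R=O(\log t)$. \qed

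\end{document}
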